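\documentclass{article}
\usepackage[left=3.2cm,right=3.2cm]{geometry}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\ii}{\mathrm{i}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title{Maximum and multiplicative chaos for dimer height functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove that the maximum of the centered height function of a dimer model over a region of diameter $N$ is $(\sqrt2/\pi+o(1))\log N$, and that the exponential of the height function converges to Gaussian multiplicative chaos in the whole subcritical range. This holds for the non-degenerate liquid Gibbs measures on any periodic planar bipartite graph, which include lozenge and domino tilings of every non-frozen slope, and inside the arctic circle of the Aztec diamond. Both cases follow from a general criterion on the correlation kernel at mesoscopic scales. The proof adapts the comparison of cumulants by which Lambert \cite{Lam} deduced a mesoscopic CLT from sine-kernel asymptotics. To pass from cumulants to large deviations, we prove a Lee--Yang theorem which is valid for every planar bipartite graph with positive weights.
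\end{abstract}

\tableofcontents

\section{Introduction and results}

Let $\Gamma$ be a finite, simple, connected bipartite plane graph which has a perfect matching and carries positive edge weights. The dimer measure on $\Gamma$ gives each perfect matching $M$ a probability proportional to the product of the weights of its edges. By a {\bf planar dimer measure} we mean such a measure, or a local limit of such measures along subgraphs which exhaust an infinite plane graph. On the square and hexagonal lattices, these are random tilings by dominoes and lozenges. By the results of Kasteleyn and Kenyon \cite{Kas,K97}, the edges of $M$ form a determinantal process: for distinct edges,
\begin{equation}\label{det}
\P[e_1,\dots,e_k\in M]=\det_{k\times k}\big[L(e_j,e_l)\big]\ .
\end{equation}
The {\bf centered height function} $h$ is defined on the faces, up to an additive constant, by
\begin{equation}\label{height}
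h(v)-h(u)=\sum_{e\in\wp}\sgn(e)\big(\1_{e\in M}-\P[e\in M]\big)\ .
\end{equation}
Here $\wp$ is any dual path from $u$ to $v$, and $\sgn(e)=\pm1$ according to whether $\wp$ crosses $e$ with the white vertex on its left or on its right. In this article we determine how far the height deviates from its mean.

\begin{theorem}\label{thm:main}
Consider one of the following models.
\begin{itemize}
\item[i)] A non-degenerate liquid Gibbs measure on a periodic planar bipartite graph, as defined in section~\ref{sect:context}. We let $\D=\R^2$, and $h=0$ on a fixed face.
\item[ii)] The uniform dimer measure on the Aztec diamond of order $N$, drawn in the square $[0,N]^2$. We let $\D$ be the open disc inscribed in $[0,1]^2$, and $h=0$ on the outer face.
\end{itemize}
For any compact set $S\subset\D$ with non-empty interior, as $N\to\infty$,
\begin{equation}\label{max}
\frac1{\log N}\max_{u\in NS}h(u)\ \longrightarrow\ \frac{\sqrt2}{\pi}\qquad\text{in probability},
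\end{equation}
and the same holds for $-h$. Moreover, both models satisfy the hypotheses, and hence the conclusions, of theorem~\ref{thm:general} below.
\end{theorem}

\proof Sections~\ref{sect:periodic} and~\ref{sect:aztec}.\qed\\

The limit (\ref{max}) does not depend on the graph, the weights or the slope. It is the value suggested by the Gaussian free field. Kenyon \cite{K01} proved that this field is the scaling limit of the domino height function in Temperleyan domains, and similar results are now known in many other settings; see \cite{CJY,BG} for the Aztec diamond and \cite{BGG} for recent developments. These theorems describe typical fluctuations of averages of $h$. The maximum, however, is attained at a face where $h$ exceeds its mean by about $\sqrt{\log N}$ standard deviations, and all scales between $1$ and $N$ contribute to it equally.

The leading order of the maximum is known for the discrete Gaussian free field \cite{BDG} and for real-valued Ginzburg--Landau fields with convex potential \cite{BW}. In random matrix theory there are much finer results on maxima and on multiplicative chaos, see for instance \cite{CFLW,BF,PZ,LN,AZ,LNPZ}. Less is known for dimers. Along a row of a lozenge tiling, height differences are sums of independent Bernoulli variables. This gives upper bounds of the right order without the sharp constant, cf.~\cite{CMT}. For the Gibbs measures, their Laplace transforms are Toeplitz determinants, so the Fisher--Hartwig formula gives sharp information about a single row. A lower bound in (\ref{max}) requires joint exponential moments at points in general position. Dub\'edat \cite{Dub} obtained the asymptotics of such moments for \emph{imaginary} exponents. To our knowledge, neither the limit (\ref{max}) nor the convergence of $e^{\gamma h}$ to a chaos measure in the plane has been established for any dimer model.\\

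Our starting point is the main idea of \cite{Lam}, which builds on \cite{Sos,JL}. Suppose that, after a change of coordinates which unfolds the process, a correlation kernel agrees with the sine kernel up to a polynomially small error. The sine kernel has a majorant whose integral is only $O(\log N)$, so the cumulants of the two processes also agree up to a polynomially small error. A combinatorial identity then removes the cumulants of order three and higher. We formulate a two-dimensional version of this hypothesis.

Let $\mathbb G$ be a simple, connected, locally finite bipartite plane graph with bounded faces, which is invariant, together with its coloring, under $\Z^2$. We identify each edge and each face with one of its interior points, chosen periodically. Let $\D\subseteq\R^2$ be open. For each $N$, let $\P_N$ be a planar dimer measure which satisfies (\ref{det}) with a kernel $L_N$. We assume that for every compact $\mathcal K\subset\D$, the underlying graph coincides with $\mathbb G$ on $N\mathcal K$ when $N$ is large. Set
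\[
E_N(e,e')=\frac1{(1+|e-e'|)^2}+\frac{\sqrt N}{(\sqrt N+|e-e'|)^2}\ .
\]
Given a closed disc $D\subset\D$, let $\F_N$ be the set of faces in $ND$, let $\bar h$ be the average of $h$ over $\F_N$, and define
\begin{equation}\label{X}
X(u)=\sqrt2\,\pi\big(h(u)-\bar h\big)\ ,\qquad
M_N^\gamma=\frac1{|\F_N|}\sum_{u\in\F_N}\frac{e^{\gamma X(u)}}{\E\, e^{\gamma X(u)}}\,\delta_{u/N}\ .
\end{equation}

\begin{theorem}\label{thm:general}
Let $\phi$ be a smooth diffeomorphism from $\D$ onto an open subset of $\C$ and let $\epsilon\in\{0,1\}$, with $\Im\phi>0$ if $\epsilon=1$. Write $z_x=N\phi(x/N)$. Assume that there are complex functions $p,q$ on the edges, depending on $N$, such that the following holds uniformly on $N\mathcal K$ for every compact $\mathcal K\subset\D$. The functions $p$ and $q$ are bounded; for $e\neq e'$,
\begin{equation}\label{H1}\tag{H.1}
L_N(e,e')=\frac1\pi\,\Im\bigg(\frac{p(e)q(e')}{z_e-z_{e'}}+\epsilon\,\frac{p(e)\overline{q(e')}}{z_e-\overline{z_{e'}}}\bigg)+O\big(E_N(e,e')\big)\ ;
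\end{equation}
and for every dual path $\wp$ of length $O(N)$ from a face $u$ to a face $v$,
\begin{equation}\label{H2}\tag{H.2}
\sum_{e\in\wp}\sgn(e)p(e)q(e)=z_v-z_u+O(1)\ ,\qquad \sum_{e\in\wp}\sgn(e)p(e)\overline{q(e)}=O(1)\ .
\end{equation}
Let $\X$ be the centered Gaussian field with covariance
\[
G(x,y)=-\log|\phi(x)-\phi(y)|+\epsilon\log\big|\phi(x)-\overline{\phi(y)}\big|\ ,
\]
with its average over $D$ subtracted. Then, for $0<\gamma<2$, the measure $M_N^\gamma$ converges in law to the Gaussian multiplicative chaos $M^\gamma=e^{\gamma\X-\frac{\gamma^2}2\E\X^2}dx/|D|$ on $D$. Moreover, in probability,
\begin{equation}\label{thick}
\frac{\log\#\{u\in\F_N: X(u)\ge\gamma\log N\}}{\log N}\to2-\frac{\gamma^2}2\ ,\qquad \frac{\max_{\F_N}X}{\log N}\to2\ .
\end{equation}
The same statements hold for $-X$.
\end{theorem}

\proof Section~\ref{sect:proof}.\qed\\

The map $\phi$ plays the role of the unfolding, and the term with $\epsilon$ accounts for reflection at the boundary of the liquid region. The comparison of cumulants alone does not prove theorem~\ref{thm:general}. We need $\E\, e^{t(h(u)-\bar h)}$ for $t$ up to $2\sqrt2\,\pi$, whereas Laplace transforms of height differences have zeros on the line $\Im t=\pi$. One cannot expect the cumulant series to converge that far. We use analytic continuation instead, based on the following result. A complex function $\mu$ on the faces is called {\bf neutral} if it has finite support and sum zero, and we then write $h(\mu)=\sum_u\mu(u)h(u)$.

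\begin{theorem}\label{thm:LY}
For any planar dimer measure and any neutral $\mu$,
\[
\sum_u|\Im\mu(u)|<2\pi\quad\Longrightarrow\quad\E\, e^{h(\mu)}\neq0\ .
\]
\end{theorem}

\proof Section~\ref{sect:LY}.\qed\\

There is no condition on $\Re\mu$. The constant $2\pi$ is optimal, as a $4$-cycle with equal weights shows. When $\mu$ charges two faces, the theorem is a real-rootedness statement, closely related to total positivity and to the Harnack property of \cite{KOS}. We have not seen the multivariate statement before. Its proof is a count of angles in the spirit of the geometric constructions of \cite{KS}. The use of zero-free regions goes back to Yang and Lee \cite{YL}, and we exploit ours through the truncated Taylor expansion familiar from \cite{Bar}. We do not address the $\log\log N$ correction to (\ref{max}), nor the neighborhood of the arctic circle.\\

Section~\ref{sect:proof} contains the proofs of theorems~\ref{thm:general} and~\ref{thm:LY}. The hypotheses are checked for periodic graphs in section~\ref{sect:periodic} and for the Aztec diamond in section~\ref{sect:aztec}. Appendix~\ref{A:variance} bounds the variance of $\bar h$ in the latter case.

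\section{Proof of theorem~\ref{thm:general}}\label{sect:proof}

Throughout this section $N$ is large. The constants $c,C>0$ do not depend on $N$, on the faces involved, or on the order $k$ of a cumulant. We write $\kappa(Y_1,\dots,Y_k)$ for a joint cumulant, and $\kappa_k(Y)=\kappa(Y,\dots,Y)$.

\subsection{Cumulants}

Fix $k\ge2$ and faces $u_j,o_j\in\F_N$ for $j=1,\dots,k$, not necessarily distinct. Let $Y_j=h(u_j)-h(o_j)$, and let $d$ be the distance between the sets $\{u_1,o_1\}$ and $\{u_2,o_2\}$. Put $B(e,e')=(1+|e-e'|)^{-1}$, so that $B^2\le E_N\le2B$. Given dual paths $\wp_j$ from $o_j$ to $u_j$ and a cyclic permutation $\sigma$ of $\{1,\dots,k\}$, consider
\[
\sum_{e_1\in\wp_1}\cdots\sum_{e_k\in\wp_k}\ \prod_{j=1}^kB(e_j,e_{\sigma(j)})\ .
\]
An {\bf error sum} is obtained from this expression either by replacing one factor $B$ by $E_N$, or by fixing the value of one variable $e_j$.

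\begin{lemma}\label{thm:paths}
There are paths $\wp_j$ of length $O(N)$ for which all error sums are at most $k^{Ck}$. There are also such paths for which all error sums are at most $(k\log N)^{Ck}N^{3/2}d^{-2}$.
\end{lemma}

\proof Fix a convex polygon $\Pi\subset\D$ which contains $D$ in its interior. Each path will follow, at bounded distance and with $O(1)$ steps per unit length, a polygonal line in $N\Pi$ with a bounded number of sides. In particular,
\begin{equation}\label{log}
\sup_e\sum_{e'\in\wp_j}B(e,e')\le C\log N\ .
\end{equation}
Suppose that two sides make an angle of at least $c/k$, and let $\omega$ be the intersection of the lines which carry them. For $e$ and $e'$ along these sides and $R\ge1$,
\[
B(e,e')\le\frac{Ck}{1+|e-\omega|+|e'-\omega|}\ ,\qquad
\frac R{(R+|e-e'|)^2}\le Ck^2\,\frac{\sqrt R}{R+|e-\omega|}\,\frac{\sqrt R}{R+|e'-\omega|}\ .
\]
Call two paths transversal if this angle condition holds for each side of one and each side of the other. Between transversal paths, the matrix $B$ has operator norm $O(k)$ by Hilbert's inequality. The matrix $E_N$ is dominated entrywise by a matrix of trace norm $O(k^2)$, and the sum of its entries is $O(k^2\sqrt N\log^2N)$.

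For the first claim, let $\wp_j$ be a staircase whose sides have directions $\frac{\pi j}{2k}$ and $\frac{\pi j}{2k}+\frac\pi2$. These paths are pairwise transversal. An error sum is either the trace of a product of $k$ matrices, one of which is $E_N$, or a diagonal entry of a product of $k$ matrices $B$. The bound follows.

For the second claim we may assume that $d$ is large. Choose Cartesian coordinates in which the abscissae of $u_1,o_1$ differ from those of $u_2,o_2$ by at least $d/10$. Let $\wp_1$ go vertically up from $o_1$, follow the upper boundary of $N\Pi$ and come down to $u_1$. Let $\wp_2$ do the same downwards, along the lower boundary. These two paths are at distance at least $cd$. Choose the other paths to be staircases, transversal to each other and to $\wp_1,\wp_2$. Between any two of the $k$ paths, the entries of $E_N$ sum to at most $Ck^2(\log N)^2N^{3/2}/d$.

If any one link is removed from the cycle $\sigma$, the other links still connect $e_1$ to $e_2$. So in each term of an error sum, some factor $B$ is at most $Ck/d$. Bounding that factor opens the cycle into a chain. We sum the chain from its ends inwards using (\ref{log}), until only the factor $E_N$, or the fixed variable, is left. This gives the second bound.\qed\\

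The last step is the counterpart of \cite[Lemma~2.1]{Lam}. Now let
\[
G_N(u,v)=-\tfrac12\log\big(1+|z_u-z_v|^2\big)+\epsilon\log|z_u-\overline{z_v}|\ .
\]
Define $\Delta_k=\kappa(Y_1,\dots,Y_k)$ for $k\ge3$, and
\[
\Delta_2=\Cov(Y_1,Y_2)-\frac{G_N(u_1,u_2)-G_N(u_1,o_2)-G_N(o_1,u_2)+G_N(o_1,o_2)}{2\pi^2}\ .
\]

\begin{proposition}\label{thm:cumulant}
For all $k\ge2$, we have $|\Delta_k|\le k^{Ck}$ and $|\Delta_k|\le(k\log N)^{Ck}N^{3/2}d^{-2}$.
\end{proposition}

\proof Take either system of paths from lemma~\ref{thm:paths}. Call a quantity negligible if it is at most $k^{Ck}$ times the largest error sum. We must show that $\Delta_k$ is negligible.

For edges $e_1,\dots,e_k$ which need not be distinct, let $L_{jl}=L_N(e_j,e_l)-\1_{e_j=e_l}\1_{j>l}$. Then $\P[e_1,\dots,e_k\in M]=\det[L_{jl}]$. Indeed, if $j<l$ are consecutive occurrences of the same edge, subtracting row $j$ from row $l$ and expanding along the new row removes the index $l$. The identity holds for every subfamily, so the joint cumulant of the indicators is the sum over the cyclic permutations only. By (\ref{height}),
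\begin{equation}\label{cyc}
\kappa(Y_1,\dots,Y_k)=(-1)^{k-1}\sum_{\sigma\text{ cyclic}}\ \sum_{e_j\in\wp_j}\ \prod_{j=1}^k\sgn(e_j)L_{j\sigma(j)}\ .
\end{equation}
Let $\zeta_j=z_{e_j}+c_0j/k$, where $c_0>0$ is a small constant. Since $\phi$ is bi-Lipschitz on compact sets, $|\zeta_j-\zeta_l|^{-1}\le CkB(e_j,e_l)$ for $j\neq l$, even if $e_j=e_l$. Write
\[
(\zeta^+,p^+,q^+)=(\zeta,p,q)\ ,\quad(\zeta^-,p^-,q^-)=(\bar\zeta,-\bar p,\bar q)\ ,\quad
L^0_{jl}=\frac1{2\pi\ii}\sum_{s,t=\pm}\epsilon_{st}\frac{p^s(e_j)q^t(e_l)}{\zeta^s_j-\zeta^t_l}\ ,
\]
where $\epsilon_{st}=1$ if $s=t$ and $\epsilon_{st}=\epsilon$ otherwise. By (\ref{H1}), $|L^0_{jl}|\le CkB(e_j,e_l)$ and $|L_{jl}-L^0_{jl}|\le CkE_N(e_j,e_l)$. Replacing the factors $L$ by $L^0$ in (\ref{cyc}), one at a time, produces a negligible error.

Expand the product of the factors $L^0$. Each variable $e_j$ appears in a coefficient $\sgn(e_j)p^s(e_j)q^t(e_j)$ and in two Cauchy kernels. Suppose that $s\neq t$ for some $j$. By (\ref{H2}), the partial sums of this coefficient along $\wp_j$ are bounded, so we sum by parts in $e_j$. One step along $\wp_j$ changes a Cauchy kernel by $O(k^2B^2)$, and in the boundary term the variable $e_j$ is fixed. Hence these terms are negligible.

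In the remaining terms each $j$ carries a single sign $s_j$. The product of the coefficients does not depend on $\sigma$. Neither does $\prod_j\epsilon_{s_js_{\sigma(j)}}$, which equals $1$ if all signs agree and $\epsilon$ otherwise. For $k\ge3$ these terms therefore cancel, by the classical identity (cf.~\cite{K01})
\begin{equation}\label{cauchy}
\sum_{\sigma\text{ cyclic}}\prod_{j=1}^k\frac1{x_j-x_{\sigma(j)}}=0\ ,
\end{equation}
valid for distinct $x_1,\dots,x_k$. To check (\ref{cauchy}), note that inserting $k$ between $j$ and $l$ in a cycle on $\{1,\dots,k-1\}$ multiplies the product by $\frac1{x_j-x_k}-\frac1{x_l-x_k}$, which sums to zero around the cycle.

Let $k=2$. By the first part of (\ref{H2}) and the same summation by parts, we may replace $\sgn(e)p(e)q(e)$ by the increment $\delta z$ of $z$ along the dual edge, on both paths. What remains is
\[
-\frac1{2\pi^2}\sum_{e_1,e_2}\Re\bigg(\frac{\delta z_1\,\delta z_2}{(\zeta_1-\zeta_2)^2}-\epsilon\,\frac{\delta z_1\,\overline{\delta z_2}}{(\zeta_1-\overline{\zeta_2})^2}\bigg)\ .
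\]
By Taylor's formula, each term differs by $O(B(e_1,e_2)^3)$ from the mixed second difference of $G_N/2\pi^2$ along the two dual edges. These differences telescope, so $\Delta_2$ is negligible.\qed\\

For $j\ge0$, let $X_j(u)$ be the average of $X$ over the faces of $\F_N$ within distance $Ne^{-j}$ of $u$, and let $X_\infty=X$. Define $\X_j(x)$ in the same way. Put $\ell(u,v)=\log_+\frac N{1+|u-v|}$. Averaging the case $k=2$ over $o_1,o_2\in\F_N$ gives $\Cov(X(u),X(v))=\ell(u,v)+O(1)$. Hence
\begin{equation}\label{cov}
\Cov\big(X_a(u),X_b(v)\big)=\min\{a,b,\ell(u,v)\}+O(1)\ ,\qquad 0\le a,b\le\infty\ .
\end{equation}
By the second bound on $\Delta_2$, the covariance of $X(u)$ and $X(v)$ differs by $o(1)$ from that of $\X(u/N)$ and $\X(v/N)$, uniformly for $|u-v|\ge N^{4/5}$. Together with (\ref{cov}), this shows that if $u/N\to x$ and $v/N\to y$, then
\begin{equation}\label{covlim}
\Cov\big(X_a(u),X_b(v)\big)\to\Cov\big(\X_a(x),\X_b(y)\big)
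\end{equation}
for fixed $a,b\le\infty$, except when $a=b=\infty$ and $x=y$.

\subsection{The zero-free region}\label{sect:LY}

\noindent{\it Proof of theorem~\ref{thm:LY}.}
On a fixed finite set of faces, the admissible $\mu$ form a connected open set, and $\E\, e^{h(0)}=1$. By Hurwitz's theorem it is enough to consider a finite graph $\Gamma$, which we view on the sphere. Choose Kasteleyn signs \cite{Kas}: their product along the boundary walk of a face of length $2m$ is $(-1)^{m+1}$. This also holds for the outer face, since the number of vertices is even.

Since $\mu$ is neutral, it is the divergence of a flow on the dual graph. So $h(\mu)=\sum_ea_e(\1_{e\in M}-\P[e\in M])$ for some $a_e\in\C$ whose alternating sum around each face $f$ is $\mu(f)$. Let $A(b,w)$ be the product of the sign, the weight and $e^{a_e}$ for the edge $e=bw$. By Kasteleyn's theorem, $\E\, e^{h(\mu)}$ is a non-zero multiple of $\det A$.

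Let $f$ be a face of a connected subgraph of $\Gamma$, with a boundary walk of length $2m(f)$. This walk has $m(f)$ white corners $b_-\to w\to b_+$, and we set
\[
\Omega(f)=(-1)^{m(f)+1}\prod_{\text{white corners of }f}\frac{A(b_+,w)}{A(b_-,w)}\ .
\]
With the appropriate orientation of the sphere, $\Omega(f)$ is a positive multiple of $e^{\mu(f)}$ for every face $f$ of $\Gamma$. A face $f'$ of a connected subgraph is an open disc. If it contains $n_0$ vertices, $n_1$ edges and $n_2$ faces of $\Gamma$, then $n_0-n_1+n_2=1$ and $\sum_{f\subset f'}m(f)=m(f')+n_1$. The $n_1$ inner edges cancel in $\prod_{f\subset f'}\Omega(f)$, so
\begin{equation}\label{merge}
\Omega(f')=(-1)^{n_0}\prod_{f\subset f'}\Omega(f)\ .
\end{equation}
We call $f'$ even or odd according to the parity of $n_0$.

Suppose that $\det A=0$, and let $\psi\neq0$ satisfy $\sum_b\psi(b)A(b,w)=0$ for all $w$. Consider the edges whose black endpoint lies in the support of $\psi$. Let $\Gamma'$ be a connected component of the graph they form, with $n_B$ black vertices, $n_W$ white vertices, $n_E$ edges and $n_F$ faces. A perfect matching of $\Gamma$ matches every black vertex of $\Gamma'$ inside $\Gamma'$, so it matches exactly $n_W-n_B$ vertices of $\Gamma'$ outside $\Gamma'$. Each odd face contains a vertex matched to $\Gamma'$. Hence there are at most $n_W-n_B$ odd faces.

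To each white corner of $\Gamma'$ assign the angle
\[
\vartheta=\bigg|\arg\bigg(-\frac{\psi(b_+)A(b_+,w)}{\psi(b_-)A(b_-,w)}\bigg)\bigg|\in[0,\pi]\ .
\]
At a white vertex $w$ of $\Gamma'$, the non-zero numbers $\psi(b)A(b,w)$ sum to zero, so they do not lie in an open half-plane. The angles $\pi-\vartheta$ between cyclically consecutive ones therefore add up to at least $2\pi$. Summing over $w$ and using Euler's formula,
\begin{equation}\label{upper}
\sum\vartheta\le\pi(n_E-2n_W)=\pi\big(n_F-2-(n_W-n_B)\big)\ .
\end{equation}
Around a face $f'$ the values of $\psi$ cancel, so the product of the numbers inside $\arg$ is $-\Omega(f')$. If $f'$ is even, (\ref{merge}) shows that its angles add up to at least $\pi-\sum_{f\subset f'}|\Im\mu(f)|$. Summing over the even faces,
\[
\sum\vartheta\ge\pi\big(n_F-(n_W-n_B)\big)-\sum_f|\Im\mu(f)|\ .
\]
Comparison with (\ref{upper}) gives $\sum_f|\Im\mu(f)|\ge2\pi$.\qed

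\subsection{Exponential moments}

For a bounded centered random variable $Y$, let $\mathcal R(Y)=\log\E\, e^Y-\frac12\Var Y$.

\begin{lemma}\label{thm:interp}
For every $T>0$ there are $C_T>0$, $\theta\in(0,1)$ and numbers $c_{k,K}$ with $\sum_k|c_{k,K}|\le C_T$, such that the following holds for every planar dimer measure. Let $\mu$ be real and neutral with $\sum|\mu(u)|\le T$, and suppose that $\Var(h(u)-h(o))\le V$ for all $u,o$ in its support. Then for all $K\ge3$,
\[
\bigg|\mathcal R\big(h(\mu)\big)-\sum_{k=3}^Kc_{k,K}\,\kappa_k\big(h(\mu)\big)\bigg|\le C_TV\theta^K\ .
\]
\end{lemma}

\proof The variable $Y=h(u)-h(o)$ takes finitely many values in a coset of $\Z$. By theorem~\ref{thm:LY}, $\E\, e^{tY}\neq0$ for $|\Im t|<\pi$, so the zeros of its generating polynomial are negative. Thus $Y$ is a sum of independent centered Bernoulli variables, and $\log\E\, e^{tY}\le e^{|t|}V$ for real $t$. Now $h(\mu)$ is $\frac12\sum|\mu(u)|$ times a convex combination of such variables. By Jensen's inequality, $\log|\E\, e^{th(\mu)}|\le e^TV$ for $|\Re t|<2$.

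By theorem~\ref{thm:LY} again, $F(t)=\mathcal R(th(\mu))$ extends analytically to the rectangle $|\Re t|<2$, $|\Im t|<2\pi/T$. There $\Re F\le C_TV$, and $F(0)=0$. Let $\chi$ be the conformal map from the unit disc onto this rectangle with $\chi(0)=0$ and $\chi'(0)>0$, and let $\theta=\chi^{-1}(1)$. By Carath\'eodory's inequality, the Taylor coefficients $b_n$ of $F\circ\chi$ are at most $2C_TV$ in modulus. So $F(1)=\sum_{n\le K}b_n\theta^n+O_T(V\theta^K)$. Since $F(t)=\sum_{k\ge3}\kappa_k(h(\mu))t^k/k!$ near $0$, the lemma holds with
\[
c_{k,K}=\frac1{k!}\sum_{n\le K}\theta^n\,[\zeta^n]\chi(\zeta)^k\ ,\qquad|c_{k,K}|\le\frac{\|\chi\|_\infty^k}{k!\,(1-\theta)}\ .
\]
\qed

\begin{proposition}\label{thm:exp}
Fix $T>0$. The following estimates are uniform as $N\to\infty$.
\begin{itemize}
\item[a)] If $\mu$ is real, neutral and supported in $\F_N$, with $\sum|\mu(u)|\le T$, then $\mathcal R(h(\mu))=o(\log N)$.
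\item[b)] Let $Y=\sum_{n\le T}\lambda_nX_{j_n}(v_n)$, where $j_n\le\frac1{10}\log N$, and let $\alpha,\beta,\lambda_n\in[-T,T]$. If $|u-v|\ge N^{4/5}$ or $\alpha\beta=0$, then
\[
\mathcal R\big(\alpha X(u)+\beta X(v)+Y\big)=\mathcal R\big(\alpha X(u)\big)+\mathcal R\big(\beta X(v)\big)+o(1)\ .
\]
\end{itemize}
\end{proposition}

\proof By (\ref{cov}), lemma~\ref{thm:interp} applies with $V=C\log N$. For a), proposition~\ref{thm:cumulant} and multilinearity give $|\kappa_k(h(\mu))|\le T^kk^{Ck}$ for $k\ge3$. Let $N\to\infty$ and then $K\to\infty$.

For b), expand $\kappa_k(\alpha X(u)+\beta X(v)+Y)-\kappa_k(\alpha X(u))-\kappa_k(\beta X(v))$ by multilinearity. Every remaining term contains both $X(u)$ and $X(v)$, or at least one $X_{j_n}(v_n)$; we list those arguments first. Up to a factor $C^k$, the term is an average of $\kappa(Y_1,\dots,Y_k)$ over independent faces. Each $o_j$ is uniform in $\F_N$, and each $u_j$ is $u$, or $v$, or uniform in a set of at least $cN^{9/5}$ faces. Therefore $d\ge N^{4/5}$ except with probability $O(N^{-1/5})$. By proposition~\ref{thm:cumulant}, the whole difference is at most $(k\log N)^{Ck}N^{-1/10}$. We conclude by applying lemma~\ref{thm:interp} to the three variables, with $K=\lceil(\log\log N)^2\rceil$.\qed

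\subsection{Multiplicative chaos and the maximum}

We use the truncated second moment method of Berestycki \cite{Ber}, which was adapted to asymptotically Gaussian fields in \cite{LOS}. The maximum is then read off from the chaos as in \cite{CFLW}.

Fix $0<\gamma<2$, a continuous function $f\ge0$ on $D$, and $\eta>0$ with $\gamma^2/2+\gamma\eta+2\eta<2$. Let $W_a(u)=e^{\gamma X_a(u)}/\E\, e^{\gamma X_a(u)}$, and let $M_{N,a}$ be the average of $f(u/N)W_a(u)$ over $\F_N$. Thus $M_{N,\infty}=M_N^\gamma(f)$. The main step is
\begin{equation}\label{L1}
\lim_{J\to\infty}\limsup_{N\to\infty}\E\big|M_{N,\infty}-M_{N,J}\big|=0\ .
\end{equation}

Fix an integer $J$, and let $a,b\in\{J,\infty\}$. For bounded $\lambda$ and $0\le j\le\log N$, we have uniformly as $N\to\infty$,
\begin{align}
\log\E\big[W_a(u)W_b(v)e^{\lambda X_j(u)}\big]
={}&\gamma^2\Cov\big(X_a(u),X_b(v)\big)+\gamma\lambda\Cov\big(X_a(u)+X_b(v),X_j(u)\big)\notag\\
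&+\tfrac12\lambda^2\Var X_j(u)+o\big(1+j+\ell(u,v)\big)\ .\label{tilt}
\end{align}
This follows from part b) of proposition~\ref{thm:exp} if $j+\ell(u,v)\le\frac1{10}\log N$, and from part a) otherwise. The same formula holds with $W_b(v)$ and all the terms involving $v$ deleted. Take $\lambda=\eta$ and use (\ref{cov}) and Markov's inequality. For $j\le\min\{a,\log N\}$ and $|u-v|\ge\delta N$, we obtain
\begin{align}
\E\big[W_a(u)\,;\,X_j(u)>(\gamma+\eta)j\big]&\le Ce^{-\eta^2j/3}\ ,\label{tail1}\\
\E\big[W_a(u)W_b(v)\,;\,X_j(u)>(\gamma+\eta)j\big]&\le C_\delta e^{-\eta^2j/3}\ ,\label{tail2}
\end{align}
with constants which do not depend on $J$.

Fix a large integer $j_0$. Let $A_a(u)$ be the event that $X_j(u)\le(\gamma+\eta)j$ for all integers $j_0\le j\le\min\{a,\log N\}$, and put $\widetilde W_a(u)=W_a(u)\1_{A_a(u)}$. By (\ref{tail1}), replacing $W_a$ by $\widetilde W_a$ changes $M_{N,a}$ by $O(e^{-\eta^2j_0/3})$ in $L^1$. So (\ref{L1}) follows if, for fixed $j_0$, the second moment
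\begin{equation}\label{L2}
\frac1{|\F_N|^2}\sum_{u,v}f\Big(\frac uN\Big)f\Big(\frac vN\Big)\,\E\Big[\big(\widetilde W_\infty(u)-\widetilde W_J(u)\big)\big(\widetilde W_\infty(v)-\widetilde W_J(v)\big)\Big]
\end{equation}
tends to $0$ as $N\to\infty$ and then $J\to\infty$.

Consider first the pairs with $|u-v|<\delta N$, where $\delta<e^{-j_0-1}$. We discard the cross terms, which are non-positive. For the other two, use the constraint in $A_a(u)$ at $j=\lfloor\min\{a,\ell(u,v)\}\rfloor$, and (\ref{tilt}) with $\lambda=-\gamma$:
\[
\E\big[\widetilde W_a(u)\widetilde W_a(v)\big]\le e^{\gamma(\gamma+\eta)j}\,\E\big[W_a(u)W_a(v)e^{-\gamma X_j(u)}\big]
\le Ce^{(\gamma^2/2+\gamma\eta)j+\eta\ell(u,v)}\le Ce^{(2-\eta)\ell(u,v)}\ .
\]
These pairs contribute at most $C\delta^\eta$ to (\ref{L2}).

Now let $|u-v|\ge\delta N$ and fix $J_1\le J$. By (\ref{tail2}), we may replace all the events $A_a$ by $A_{J_1}$ at a cost $O_\delta(e^{-\eta^2J_1/3})$. Suppose that $u/N\to x$ and $v/N\to y$, and consider the law of the vector $(X_j(u),X_j(v))_{j_0\le j\le J_1}$ weighted by $W_a(u)W_b(v)$. By proposition~\ref{thm:exp}~b) and (\ref{covlim}), its Laplace transform converges. The limit measure has total mass $\exp(\gamma^2\Cov(\X_a(x),\X_b(y)))$. It is proportional to the law of $(\X_j(x),\X_j(y))_j$, with each coordinate shifted by its covariance with $\gamma\X_a(x)+\gamma\X_b(y)$. As $J\to\infty$, the mass and the shift converge to their values for $a=b=\infty$. Each coordinate has positive variance, so the boundary of $A_{J_1}(u)\cap A_{J_1}(v)$ is a null set for the limit. Hence the four terms in (\ref{L2}) cancel in the limit. They are bounded by $C_\delta$, so dominated convergence applies to the sum. Letting $J_1\to\infty$ and then $\delta\to0$ proves (\ref{L1}).

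For fixed $J$, proposition~\ref{thm:exp}~b) shows that the finite-dimensional distributions of $X_J$ converge to those of $\X_J$. It also shows that $\E[W_J(u)W_J(v)]$ converges uniformly to a continuous function on $D^2$. Approximating $M_{N,J}$ in $L^2$ by Riemann sums with a fixed number of terms, we get
\[
M_{N,J}\ \Rightarrow\ M_J:=\frac1{|D|}\int_Df(x)\,e^{\gamma\X_J(x)-\frac{\gamma^2}2\Var\X_J(x)}dx\ ,
\]
jointly for finitely many values of $J$. By (\ref{L1}) and Fatou's lemma, $(M_J)$ is a Cauchy sequence in $L^1$. Its limit is by definition $M^\gamma(f)$. Using (\ref{L1}) once more, $M^\gamma_N(f)\Rightarrow M^\gamma(f)$. Since $f\ge0$ is arbitrary, the random measures converge in law.

It remains to prove (\ref{thick}). By proposition~\ref{thm:exp}~a), $\E\, e^{\lambda X(u)}=N^{\lambda^2/2+o(1)}$ for every real $\lambda$, uniformly in $u$. So for every $\gamma>0$, the expected number of faces with $X(u)\ge\gamma\log N$ is at most $N^{2-\gamma^2/2+o(1)}$. This gives both upper bounds. For $0<\gamma<2$ and $\eta>0$, let $\mathcal T$ be the set of faces with $|X(u)-\gamma\log N|\le\eta\log N$. By the same estimate, the expected $M^\gamma_N$-mass of its complement is at most $N^{-\eta^2/2+o(1)}$. We have $\E M^\gamma(D)=1$, so $M^\gamma(D)>0$ almost surely by the zero-one law for Gaussian chaos \cite{RV}. Thus, with probability tending to $1$, the set $\mathcal T$ has mass at least $1/\log N$. Each of its faces has mass at most $N^{-2+\gamma^2/2+\gamma\eta+o(1)}$, so
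\[
\#\mathcal T\ge N^{2-\gamma^2/2-\gamma\eta-o(1)}\ .
\]
Since $\gamma<2$ and $\eta>0$ are arbitrary, both lower bounds follow. The whole argument applies equally to $-X$.\qed

\section{Periodic dimer models}\label{sect:periodic}

\subsection{General context}\label{sect:context}

Suppose that $\mathbb G$ has a periodic perfect matching and carries periodic positive weights, which may include a magnetic field. Let $K(b,w)$ be a real periodic Kasteleyn matrix. For $b,w$ in a fundamental domain and $\theta\in(\R/2\pi\Z)^2$, put $\widehat K(\theta)_{bw}=\sum_{m\in\Z^2}K(b,w+m)e^{\ii m\cdot\theta}$. By \cite[Section~4]{KOS}, the associated ergodic Gibbs measure satisfies (\ref{det}) with
\begin{equation}\label{KOS}
L(e,e')=K(e)K^{-1}(w_e,b_{e'})\ ,\qquad K^{-1}(w+m,b)=\int\big(\widehat K(\theta)^{-1}\big)_{wb}\,e^{\ii m\cdot\theta}\frac{d\theta}{4\pi^2}\ ,
\end{equation}
where $w_e$ and $b_e$ are the endpoints of $e$. We call this measure {\bf non-degenerate liquid} if $\det\widehat K$ has exactly two distinct zeros $\pm\theta_0$, and its differential at these points is an invertible map $\R^2\to\C$. By the Harnack property \cite{KOS}, this covers the liquid phase except for the real nodes of the spectral curve. For uniform lozenge and domino tilings, it covers every slope in the interior of the Newton polygon.

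These measures have a trivial tail \cite[Chapter~9]{She}. They are therefore almost sure local limits of their conditional laws given the dimers outside a large box. Such a conditional law is itself a limit of dimer measures on a finite connected subgraph, obtained by sending the weights of the prescribed dimers to infinity. So these are planar dimer measures in our sense.

\subsection{Asymptotics of the kernel}

\noindent{\it Proof of theorem~\ref{thm:main} in case i).}
The matrix $\widehat K(\theta_0)$ has corank one. Let $U$ and $V$ be right and left null vectors, extended to $\mathbb G$ by $U(w+m)=e^{\ii m\cdot\theta_0}U(w)$ and $V(b+m)=e^{-\ii m\cdot\theta_0}V(b)$. Then $KU=0$ and $VK=0$. We take $p(e)=K(e)U(w_e)$ and $q(e)=V(b_e)$.

The function $pq$ is a periodic divergence-free flow from black to white vertices. Its mean current $\mathrm J\in\C^2$ is given by $V\,\nabla\widehat K(\theta_0)\,U=\ii\mathrm J$. Its flux across a dual path from $u$ to $v$ is therefore $\phi(v-u)+O(1)$, where $\phi(x)=x_1\mathrm J_2-x_2\mathrm J_1$. The vector $\mathrm J$ is a non-zero multiple of $\nabla\det\widehat K(\theta_0)$, so $\phi$ is a linear isomorphism $\R^2\to\C$.

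The flow $p\bar q$ is also divergence-free, and translation by $m$ multiplies it by $e^{2\ii m\cdot\theta_0}$. This character is non-trivial because $\theta_0\neq-\theta_0$. After adding a constant, the primitive of the flow on the faces transforms by the same character, so it is bounded. This proves (\ref{H2}).

Near $\theta_0$, the singular part of $(\widehat K(\theta)^{-1})_{wb}$ is $U(w)V(b)/(\ii\mathrm J\cdot(\theta-\theta_0))$. Exchanging $\theta_0$ and $-\theta_0$ if necessary, we may assume that $\Im(\mathrm J_1/\mathrm J_2)>0$. In this notation, the asymptotics of the Fourier coefficients (\ref{KOS}) proved in \cite[Lemma~4.4]{KOS} read
\[
K^{-1}(w,b)=\frac1\pi\,\Im\frac{U(w)V(b)}{\phi(w-b)}+O\big(|w-b|^{-2}\big)\ .
\]
This is (\ref{H1}) with $\epsilon=0$, so theorem~\ref{thm:general} applies to every closed disc. By proposition~\ref{thm:cumulant} on a larger disc, $\Var\bar h=O(\log N)$, so $\bar h/\log N\to0$ in probability. The set $S$ lies between two closed discs, and (\ref{max}) follows from (\ref{X}) and (\ref{thick}).\qed

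\section{The Aztec diamond}\label{sect:aztec}

In this model the slope varies in space, and the unfolding $\phi$ is not linear. We derive the asymptotics (\ref{H1}) at all distances by a saddle point analysis on two explicit circles.

\subsection{A contour integral formula}

The white vertices are $\{\frac12,\dots,N-\frac12\}\times\{0,\dots,N\}$ and the black vertices are $\{0,\dots,N\}\times\{\frac12,\dots,N-\frac12\}$. They are adjacent when $w-b=(\pm\frac12,\pm\frac12)$. We let $K(b,w)=-1$ if $w-b=(-\frac12,\frac12)$, and $K(b,w)=1$ on the other edges. Define
\[
P_w(z)=z^{-w_1-\frac12}(z+1)^{w_2}(z-1)^{N-w_2}\ ,\qquad Q_b(z)=z^{b_1}(z+1)^{-b_2-\frac12}(z-1)^{b_2-N-\frac12}\ .
\]
With $m=w_1-b_1-\frac12$ and $l=w_2-b_2+\frac12$, we have $P_wQ_b=z^{-m-1}(z+1)^{l-1}(z-1)^{-l}$. For $w-b=(\frac12,-\frac12),(-\frac12,-\frac12),(\frac12,\frac12),(-\frac12,\frac12)$, the product $K(b,w)P_wQ_b$ equals respectively
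\begin{equation}\label{four}
\frac1{z(z+1)}\ ,\qquad\frac1{z+1}\ ,\qquad\frac1{z(z-1)}\ ,\qquad-\frac1{z-1}\ .
\end{equation}
These four terms sum to zero, so $KP=0$ and $QK=0$ on the whole lattice. Let $t(\zeta)=\frac{\zeta-1}{\zeta+1}$. Let $\mathcal C_0=\{|z|=\rho\}$ and $\mathcal C_1=\{|t(\zeta)|=\tau\}$, oriented counterclockwise in $z$ and in $t$ respectively.

\begin{lemma}
For all $\rho,\tau>0$, we have $K^{-1}(w,b)=I+I_0$, where
\[
I=\frac1{(2\pi\ii)^2}\oint_{\mathcal C_1}\oint_{\mathcal C_0}\frac{P_w(z)Q_b(\zeta)}{z-\zeta}\,dz\,d\zeta\ ,\qquad
I_0=\frac{-1}{(2\pi\ii)^2}\oint_{\mathcal C_1}\oint_{\mathcal C_0}\frac{z^{-m-1}\,t(\zeta)^{-l}}{(z-\zeta)(\zeta+1)}\,dz\,d\zeta\ .
\]
\end{lemma}

This is a form of the formula in \cite{CJY}; we verify it in our conventions.

\proof The sum of the two integrands has no pole at $z=\zeta$ or at $\zeta=\infty$, so we may take $\rho$ and $\tau$ small. Then $I_0=\1_{m\ge0}\Res_1P_wQ_b$. For $w_1=-\frac12$, both $I$ and $I_0$ vanish. For $w_1=N+\frac12$, we have $I=-\Res_1P_wQ_b=-I_0$. We may thus compute $\sum_wK(b',w)(I+I_0)$ by summing over all four lattice neighbors of $b'$. Since $KP=0$, the sum vanishes unless $b_1'=b_1$. In that case it is the residue of $t^{b_2-b_2'-1}dt$ at $t=0$, which is $\1_{b=b'}$.\qed\\

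For $x\in\D$ and $\Im z>0$, let
\[
S_x(z)=-x_1\log z+x_2\log(z+1)+(1-x_2)\log(z-1)\ .
\]
From now on $x=w/N$, $y=b/N$ and $r=|w-b|$, with $x,y$ in a compact subset of $\D$. We have $P_w=z^{-1/2}e^{NS_x}$ and $Q_b=(z^2-1)^{-1/2}e^{-NS_y}$. The critical points of $S_x$ solve $(1-x_1)z^2+(1-2x_2)z+x_1=0$, and we let $\phi(x)$ be the one in the upper half-plane. Then
\begin{equation}\label{radii}
|\phi(x)|^2=\frac{x_1}{1-x_1}\ ,\qquad|t(\phi(x))|^2=\frac{1-x_2}{x_2}\ ,
\end{equation}
so $\phi$ is a diffeomorphism from $\D$ onto the upper half-plane. We choose $\rho=|\phi(x)|$ and $\tau=|t(\phi(y))|$.

On $\mathcal C_0$, the function $\Re S_x$ is strictly concave in $\cos\arg z$. So on the upper half of $\mathcal C_0$ it has a unique maximum, at $\phi(x)$, and this maximum is non-degenerate. The same holds for $-\Re S_y$ on $\mathcal C_1$ at $\phi(y)$, because
\[
-\Re S_y=y_1\log|1+t|+(1-y_1)\log|1-t|-(1-y_2)\log|t|-\log2\ .
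\]
Let $\alpha(x)$ be the square root of $-1/S_x''(\phi(x))$ whose direction is within $\pi/4$ of the tangent to $\mathcal C_0$. When $x=y$, the circle $\mathcal C_1$ crosses $\mathcal C_0$ from right to left at $\phi(x)$. Hence the direction of steepest descent for $-S_y$ along $\mathcal C_1$ is $\ii\alpha(y)$. Set
\[
g(x)=e^{N\Re S_x(\phi(x))}\ ,\qquad\mathrm p=\alpha(x)P_w(\phi(x))/g(x)\ ,\qquad\mathrm q=\alpha(y)Q_b(\phi(y))g(y)\ .
\]
The numbers $\mathrm p$ and $\mathrm q$ are bounded. We shall prove that
\begin{equation}\label{aztec}
\frac{g(y)}{g(x)}K^{-1}(w,b)=\frac1{\pi N}\,\Im\bigg(\frac{\mathrm p\,\mathrm q}{\phi(x)-\phi(y)}+\frac{\mathrm p\,\bar{\mathrm q}}{\phi(x)-\overline{\phi(y)}}\bigg)+O\bigg(\frac1{r^2}+\frac{\sqrt N}{(\sqrt N+r)^2}\bigg)\ .
\end{equation}

\subsection{The global asymptotics}

We first treat $I$. The singularity $|z-\zeta|^{-1}$ is uniformly integrable on $\mathcal C_0\times\mathcal C_1$, and the integrand decays like $\zeta^{-2}$ at infinity. Up to an exponentially small error, only the neighborhoods of the four pairs of saddle points contribute to $Ig(y)/g(x)$. Near $(\phi(x),\phi(y))$, the normalized numerator is bounded by $Ce^{-cN(|z-\phi(x)|^2+|\zeta-\phi(y)|^2)}$. The circles are transversal when $x$ is close to $y$, so on this neighborhood
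\begin{equation}\label{gauss}
\iint e^{-cN(|z-\phi(x)|^2+|\zeta-\phi(y)|^2)}\frac{|dz|\,|d\zeta|}{|z-\zeta|}\le\frac C{\sqrt N+r}\ .
\end{equation}
The conjugate pair is symmetric, and the two mixed pairs contribute $O(1/N)$. In particular,
\begin{equation}\label{Ismall}
Ig(y)/g(x)=O(N^{-1/2})\ .
\end{equation}
For $r\ge\sqrt N$, write
\[
\frac1{z-\zeta}=\frac1{\phi(x)-\phi(y)}+O\bigg(\frac{|z-\phi(x)|+|\zeta-\phi(y)|}{|x-y|\,|z-\zeta|}\bigg)\ .
\]
By (\ref{gauss}) with a smaller $c$, the error contributes $O(\sqrt N/r^2)$. The main term factorizes. By Laplace's method, the two normalized single integrals are $\sqrt{2\pi/N}\,\mathrm p$ and $\ii\sqrt{2\pi/N}\,\mathrm q$, with relative error $O(1/N)$. At the conjugate saddle points, the integrals are the negatives of their complex conjugates. Adding the four pairs, we find that $Ig(y)/g(x)$ satisfies (\ref{aztec}) when $r\ge\sqrt N$.

\subsection{The local asymptotics and uniformity}

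We turn to $I_0$. By (\ref{radii}), the gradient of $x\mapsto\Re S_x(\phi(x))$ is $\frac12\big(\log\frac{1-x_1}{x_1},\log\frac{x_2}{1-x_2}\big)$. So this function is the sum of a uniformly concave function of $x_1$ and a uniformly convex function of $x_2$. The first has slope $-\log\rho$ at $x_1$, and the second has slope $-\log\tau$ at $y_2$. Therefore
\begin{equation}\label{convex}
\rho^{-m}\tau^{-l}\,g(y)/g(x)\le Ce^{-cr^2/N}\ .
\end{equation}
Clearly $|I_0|\le C\rho^{-m}\tau^{-l}$. This settles the case of bounded $r$, as well as the case $r\ge\delta N$ for any fixed $\delta>0$.

If $r\le\delta N$ with $\delta$ small, the two circles cross at $\xi=\phi(x_1,y_2)$ and at $\bar\xi$. Integrating in $z$ by residues gives
\[
I_0=\frac1{2\pi\ii}\int_{\bar\xi}^{\xi}P_w(\zeta)Q_b(\zeta)\,d\zeta\ ,
\]
along the arc of $\mathcal C_1$ on which $|\zeta|^{-m}\le\rho^{-m}$. Integrating in $\zeta$ instead gives the same formula along the arc of $\mathcal C_0$ on which $|t|^{-l}\le\tau^{-l}$. We use the first arc if $|m|\ge|l|$, and the second otherwise. The integrand then decays exponentially away from the endpoints, at a rate of at least $cr$. Two integrations by parts near the endpoints yield
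\begin{equation}\label{I0}
I_0=\frac1\pi\,\Im\frac{P_w(\xi)Q_b(\xi)}{N(S_x'-S_y')(\xi)}+O\big(r^{-2}\rho^{-m}\tau^{-l}\big)\ ,
\end{equation}
where the denominator is of order $r$.

For $r\ge\sqrt N$, (\ref{convex}) and (\ref{I0}) give $I_0\,g(y)/g(x)=O(r^{-1}e^{-cr^2/N})=O(\sqrt N/r^2)$, so (\ref{aztec}) holds in this range. For $r\le\sqrt N$, the point $\xi$ is within $O(r/N)$ of both critical points. Hence
\[
P_w(\xi)Q_b(\xi)=P_w(\phi(x))Q_b(\phi(y))\Big(1+O\Big(\frac{r^2}N\Big)\Big)\ ,\qquad
(S_x'-S_y')(\xi)=\frac{\phi(x)-\phi(y)}{\alpha(x)\alpha(y)}\Big(1+O\Big(\frac rN\Big)\Big)\ .
\]
Thus $I_0\,g(y)/g(x)$ equals the first term in (\ref{aztec}) up to $O(r^{-2}+N^{-1/2})$. The second term is $O(1/N)$. Together with (\ref{Ismall}), this proves (\ref{aztec}) in all cases.\\

\noindent{\it Proof of theorem~\ref{thm:main} in case ii).}
Conjugating a kernel does not affect (\ref{det}), so we may take
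\[
L_N(e,e')=\frac{g(e'/N)}{g(e/N)}K(e)K^{-1}(w_e,b_{e'})\ ,\qquad p(e)=K(e)\,\alpha\, P_{w_e}(\phi)/g\ ,\qquad q(e)=\alpha\, Q_{b_e}(\phi)\,g\ ,
\]
where $\alpha$, $\phi$ and $g$ are evaluated at $e/N$. Because $\phi(x)$ is a critical point, moving it by $O(1/N)$ changes $NS_x$ by only $O(1/N)$. Hence (\ref{aztec}) gives (\ref{H1}) with $\epsilon=1$.

To prove (\ref{H2}), fix $z$ with $\Im z>0$. The flow $K(e)P_{w_e}(z)Q_{b_e}(z)$ is periodic and divergence-free. By (\ref{four}), its flux is $-1/z$ across a horizontal period and $-2/(z^2-1)$ across a vertical period. These are the two components of $\nabla_xS_x'(z)$. Its primitive on the faces is therefore $NS'_{u/N}(z)+\chi_u(z)$, with $\chi$ periodic in $u$ and smooth in $z$. Implicit differentiation gives $\nabla\phi=\alpha^2(\nabla_xS_x')(\phi)$. So on each dual edge, $\sgn(e)p(e)q(e)$ differs by $O(1/N)$ from the increment of
\[
u\mapsto z_u+\alpha(u/N)^2\chi_u\big(\phi(u/N)\big)\ .
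\]
This proves the first part of (\ref{H2}).

The flow $K(e)P_{w_e}(z)Q_{b_e}(\bar z)$ is also divergence-free. Translations multiply it by a unitary character, which is non-trivial since $\bar z/z\neq1$. It thus has a primitive $e^{2\ii N\Im S_{u/N}(z)}\tilde\chi_u(z)$, with $\tilde\chi$ periodic in $u$ and smooth in $z$. Evaluate this at $z=\phi(u/N)$ and multiply by $|\alpha(u/N)|^2$. We obtain a bounded function of $u$ whose increments equal $\sgn(e)p(e)\overline{q(e)}+O(1/N)$, again because $\phi$ is a critical point. This proves the second part of (\ref{H2}).

Theorem~\ref{thm:general} now applies to every closed disc $D\subset\D$. By lemma~\ref{thm:mean}, $\bar h$ has bounded variance, and (\ref{max}) follows as in case i).\qed

\appendix

\section{Variance of the mean height}\label{A:variance}

\begin{lemma}\label{thm:mean}
For the Aztec diamond and any closed disc $D\subset\D$, we have $\Var\bar h=O(1)$.
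\end{lemma}

\proof The heights of adjacent faces differ by at most $1$. By Minkowski's inequality, it is thus enough to bound the variance of $Y=\sum_{j=1}^{N-1}c_j\,h(n,j)$, where $n$ is an integer and $|c_j|\le C/N$. Let $\Lambda$ be the set of $j\in\{0,\dots,N-1\}$ such that the black vertex $(n,j+\frac12)$ is matched to its right. By (\ref{height}), $Y$ is the centered version of $\sum_{j\in\Lambda}F(j)$ for a function $F$ with Lipschitz constant $C/N$.

By \cite[Section~2]{Joh}, $\Lambda$ is a Krawtchouk orthogonal polynomial ensemble. Let $\mathrm K$ be its projection kernel, and let $\mathrm a$ be the recurrence coefficient in the Christoffel--Darboux formula. The weight is supported in $[0,N]$, so $\mathrm a\le N$. As in \cite[Section~3.2]{Lam},
\[
\Var Y=\frac12\sum_{j,l}\big(F(j)-F(l)\big)^2\mathrm K(j,l)^2\le\frac{C^2}{2N^2}\sum_{j,l}(j-l)^2\mathrm K(j,l)^2=\frac{C^2\mathrm a^2}{N^2}\le C^2\ .
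\]
\qed

\begin{thebibliography}{99}\small
\bibitem{AZ} F. Augeri and O. Zeitouni, \emph{Maximum of the characteristic polynomial of random Jacobi matrices}, arXiv:2512.13289.
\bibitem{Bar} A. Barvinok, \emph{Combinatorics and Complexity of Partition Functions}, Springer, 2016.
\bibitem{BW} D. Belius and W. Wu, \emph{Maximum of the Ginzburg--Landau fields}, Ann. Probab. 48 (2020).
\bibitem{Ber} N. Berestycki, \emph{An elementary approach to Gaussian multiplicative chaos}, Electron. Commun. Probab. 22 (2017).
\bibitem{BDG} E. Bolthausen, J.-D. Deuschel and G. Giacomin, \emph{Entropic repulsion and the maximum of the two-dimensional harmonic crystal}, Ann. Probab. 29 (2001).
\bibitem{BGG} G. Borot, V. Gorin and A. Guionnet, \emph{Macroscopic asymptotics in discrete beta-ensembles and random tilings}, arXiv:2601.16377.
\bibitem{BF} P. Bourgade and H. Falconet, \emph{Liouville quantum gravity from random matrix dynamics}, arXiv:2206.03029.
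\bibitem{BG} A. Bufetov and V. Gorin, \emph{Fluctuations of particle systems determined by Schur generating functions}, Adv. Math. 338 (2018).
\bibitem{CMT} P. Caputo, F. Martinelli and F. L. Toninelli, \emph{Mixing times of monotone surfaces and SOS interfaces: a mean curvature approach}, Comm. Math. Phys. 311 (2012).
\bibitem{CJY} S. Chhita, K. Johansson and B. Young, \emph{Asymptotic domino statistics in the Aztec diamond}, Ann. Appl. Probab. 25 (2015).
\bibitem{CFLW} T. Claeys, B. Fahs, G. Lambert and C. Webb, \emph{How much can the eigenvalues of a random Hermitian matrix fluctuate?}, Duke Math. J. 170 (2021).
\bibitem{Dub} J. Dub\'edat, \emph{Dimers and families of Cauchy--Riemann operators I}, J. Amer. Math. Soc. 28 (2015).
\bibitem{Joh} K. Johansson, \emph{Non-intersecting paths, random tilings and random matrices}, Probab. Theory Related Fields 123 (2002).
\bibitem{JL} K. Johansson and G. Lambert, \emph{Gaussian and non-Gaussian fluctuations for mesoscopic linear statistics in determinantal processes}, Ann. Probab. 46 (2018).
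\bibitem{Kas} P. W. Kasteleyn, \emph{Graph theory and crystal physics}, in Graph Theory and Theoretical Physics, Academic Press, 1967.
\bibitem{K97} R. Kenyon, \emph{Local statistics of lattice dimers}, Ann. Inst. H. Poincar\'e Probab. Statist. 33 (1997).
\bibitem{K01} R. Kenyon, \emph{Dominos and the Gaussian free field}, Ann. Probab. 29 (2001).
\bibitem{KOS} R. Kenyon, A. Okounkov and S. Sheffield, \emph{Dimers and amoebae}, Ann. of Math. 163 (2006).
\bibitem{KS} R. Kenyon and S. Sheffield, \emph{Dimers, tilings and trees}, J. Combin. Theory Ser. B 92 (2004).
\bibitem{Lam} G. Lambert, \emph{Mesoscopic fluctuations for unitary invariant ensembles}, arXiv:1510.03641.
\bibitem{LN} G. Lambert and J. Najnudel, \emph{Subcritical multiplicative chaos and the characteristic polynomial of the C$\beta$E}, arXiv:2407.19817.
\bibitem{LNPZ} G. Lambert, J. Najnudel, E. Paquette and O. Zeitouni, \emph{The mass of the critical C$\beta$E chaos}, arXiv:2611.38764.
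\bibitem{LOS} G. Lambert, D. Ostrovsky and N. Simm, \emph{Subcritical multiplicative chaos for regularized counting statistics from random matrix theory}, Comm. Math. Phys. 360 (2018).
\bibitem{PZ} E. Paquette and O. Zeitouni, \emph{The extremal landscape for the C$\beta$E ensemble}, arXiv:2209.06743.
\bibitem{RV} R. Rhodes and V. Vargas, \emph{Gaussian multiplicative chaos and applications: a review}, Probab. Surv. 11 (2014).
\bibitem{She} S. Sheffield, \emph{Random surfaces}, Ast\'erisque 304 (2005).
\bibitem{Sos} A. Soshnikov, \emph{The central limit theorem for local linear statistics in classical compact groups and related combinatorial identities}, Ann. Probab. 28 (2000).
\bibitem{YL} C. N. Yang and T. D. Lee, \emph{Statistical theory of equations of state and phase transitions. I}, Phys. Rev. 87 (1952).
\end{thebibliography}

\end{document}
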